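\documentclass[a4paper,12pt]{article}

\usepackage{amssymb,amsmath,amsthm,enumerate,cite}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cehz}{c_{\mathrm{EHZ}}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{Symplectic embeddings and convex bodies without central symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that all normalized symplectic capacities relative to a lagrangian plane agree up to a factor of $10$ on every convex body, in every dimension. We deduce that the ordinary Gromov width and the Ekeland--Hofer--Zehnder capacity agree up to a universal factor on all convex bodies that are time-reversible or have a centrally symmetric lagrangian projection. The main step is a sharp construction of balls in lagrangian products. It shows that the product of any convex body with its polar has Gromov width at least $2$, and that all capacities of the phase space of any convex billiard table agree up to a factor of $2$.
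\end{abstract}

\section{Introduction}

Every normalized symplectic capacity lies between the Gromov width $c_G$, which measures the largest ball that embeds into a domain, and the cylindrical capacity $c_Z$. On a convex body, the capacities that come from Hamiltonian dynamics are equal to the least action $\cehz$ of a closed characteristic on the boundary. It was long expected that $c_G=c_Z$ on convex bodies, until Haim-Kislev and Ostrover \cite{hko} found a counterexample. The asymptotic form of the conjecture survives it: is $c_Z\le C\,c_G$ for a constant $C$ that does not depend on the dimension? See \cite{osticm,go}.

To answer this question one has to construct large balls, and linear maps are far from sufficient. For a general convex body in $\R^{2n}$ they give a constant of order $n^2$ \cite{vit}. Optimal balls are known for toric and circle-invariant convex domains \cite{ghr,cgh} and for domains close to a ball \cite{abe}. Ramos \cite{ramos} found them for the lagrangian bidisk, using the integrability of the round billiard. Recently they were constructed for the product of any centrally symmetric convex body with its polar \cite{oai}.

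In this paper we construct large balls in convex bodies that are neither integrable nor centrally symmetric. We prove the asymptotic conjecture for all convex bodies in the setting of capacities relative to a lagrangian plane, and we deduce dimension-free bounds for the ordinary Gromov width.

Let us fix the notation. We write $(q,p)$ for the points of $\R^{2n}=\R^n\times\R^n$, and we let $\omega=\sum_i dq_i\wedge dp_i$ and $L_0=\{q=0\}$. A convex body is a compact convex set with nonempty interior, and a lagrangian plane is an affine lagrangian subspace. If $L$ and $L'$ are lagrangian planes, then $(X,L)\hookrightarrow(X',L')$ means that there is a symplectic embedding $\phi:\interior(X)\to\interior(X')$ with $\phi^{-1}(L')=L\cap\interior(X)$. The two model domains are
\begin{align*}
B(a)&=\left\{\pi(|q|^2+|p|^2)<a\right\},\\
Z_+(a)&=\left\{\pi(q_1^2+p_1^2)<a\right\}\cup\left\{q_1<0,\ \pi p_1^2<a\right\}.
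\end{align*}
Following Lisi and Rieser \cite{lr}, a \emph{normalized relative capacity} is a function $c(X,L)$ which is monotone under $\hookrightarrow$, scales like an area, and equals $a/2$ on both $(B(a),L_0)$ and $(Z_+(a),L_0)$. Any such function lies between
\begin{align*}
c_G(X,L)&=\sup\{a/2\mid (B(a),L_0)\hookrightarrow(X,L)\}\quad\text{and}\\
c_Z(X,L)&=\inf\{a/2\mid (X,L)\hookrightarrow(Z_+(a),L_0)\}.
\end{align*}
The first of these is the relative Gromov width of Barraud and Cornea \cite{bc}. Clearly $c_G(X)\ge 2c_G(X,L)$.

Our main results are the next two theorems.

\begin{thm}\label{thm:rel}
Let $K\subset\R^{2n}$ be any convex body and let $L$ be any lagrangian plane that meets $\interior(K)$. Then
\[c_Z(K,L)\le 10\,c_G(K,L).\]
Hence all normalized relative capacities of $(K,L)$ agree up to a factor of $10$.
\end{thm}

We call $K$ \emph{reversible} if it is invariant under an affine antisymplectic involution. An example is a compact sublevel set of a convex Hamiltonian with $H(q,-p)=H(q,p)$.

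\begin{thm}\label{thm:abs}
Let $K\subset\R^{2n}$ be a convex body.
\begin{enumerate}[(a)]
\item If $K$ is reversible, then $\cehz(K)\le 10\,c_G(K)$.
\item If the projection $Q$ of $K$ to the $q$-space satisfies $-Q\subset\alpha Q$, then $\cehz(K)\le 5(1+\alpha)^2c_G(K)$. In particular $\cehz(K)\le20\,c_G(K)$ whenever the projection of $K$ along some lagrangian subspace has a center of symmetry.
\end{enumerate}
\end{thm}

\begin{rmk}
Gluskin and Ostrover \cite{go} obtained a dimension-free comparison of $\cehz$ with $c_Z$ for centrally symmetric bodies. Their theorem does not bound the Gromov width from below. We stress that Theorem \ref{thm:rel} requires no symmetry, while Theorem \ref{thm:abs} does require some. We do not prove the asymptotic conjecture for the ordinary capacities of an arbitrary convex body.
\end{rmk}

\subsection{Lagrangian products and billiards}

Let $F\subset\R^n$ be a convex body with $0\in\interior(F)$ and let $F^\circ$ be its polar. We put
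\[F^\sharp=F^\circ\cap(-F^\circ)=\{q\in\R^n\mid |p\cdot q|\le1\text{ for all }p\in F\}.\]
All the balls in this paper come from the following theorem.

\begin{thm}\label{thm:prod}
For every such $F$ and every $a<2$, we have $(B(a),L_0)\hookrightarrow(F^\sharp\times F,L_0)$. In particular $c_G(F^\circ\times F)\ge 2$.
\end{thm}

\begin{rmk}
The constant $2$ in the first claim is optimal for every $n$. Indeed, if $F$ is a simplex and the origin tends to a vertex, then the volume of $F^\sharp\times F$ tends to $2^n/n!=\vol(B(2))$. In the second claim it is the best constant independent of $n$, because $\cehz(F^\circ\times F)$ can be equal to $2+2/n$ \cite{abks}. For $F=-F$ the Gromov width is $4$ by \cite{oai}.
\end{rmk}

\begin{cor}\label{cor:bil}
Let $T,F\subset\R^n$ be convex bodies with $T=-T$, and let
\[w=\min_{q\in\partial T}\Big(\max_{p\in F}p\cdot q-\min_{p\in F}p\cdot q\Big).\]
Then $w\le c_G(T\times F)\le c_Z(T\times F)\le 2w$.
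\end{cor}

\begin{proof}
Translate $F$ so that $0\in\interior(F)$. Then $\max_{p\in F}|p\cdot q|\ge w/2$ for $q\in\partial T$. So $\frac w2F^\sharp\subset T$, and the first inequality is a rescaling of Theorem \ref{thm:prod}. Now let $q_0\in\partial T$ attain the minimum, and choose $\xi$ such that $\xi\cdot q_0=1$ and $|\xi\cdot q|\le1$ on $T$. The functions $\xi\cdot q$ and $q_0\cdot p$ are conjugate linear coordinates, and they map $T\times F$ into a rectangle of area $2w$.
\end{proof}

If $T$ is the Euclidean unit ball, then $T\times F$ is, after exchanging the factors, the phase space of the billiard in $F$, and $w$ is the minimal width of the table. The inscribed ball of $F$ would not give this result, since its radius can be of order $w/\sqrt n$.

\subsection{Polygonal chords}\label{sub:chords}

We will compare both sides of Theorem \ref{thm:rel} with one number. Let $K$ and $L$ be as in that theorem, and place the origin in $L\cap\interior(K)$. The function
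\[h(u)=\max_{x\in K}\omega(x,u)\]
is convex, positively homogeneous, and positive for $u\neq0$. A \emph{polygonal chord} is a finite sequence $\gamma=(u_1,\dots,u_m)$ of vectors, called its edges, whose sum lies in $L$. It is \emph{closed} if the sum is zero. We define
\[\ell(\gamma)=\sum_j h(u_j),\qquad \area(\gamma)=\frac12\sum_{i<j}\omega(u_i,u_j),\qquad \A(K,L)=\inf\frac{\ell(\gamma)^2}{4\area(\gamma)},\]
where the infimum runs over the polygonal chords of positive area. The number $\A(K,L)$ is positive and finite. It does not depend on the choice of the origin in $L\cap\interior(K)$, and it is invariant under affine symplectic maps. Listing the edges in the opposite order changes the sign of the area, so every polygonal chord satisfies
\begin{equation}\label{eq:iso}
|\area(\gamma)|\le\frac{\ell(\gamma)^2}{4\A(K,L)}.
\end{equation}

This definition is modeled on Clarke's dual action principle \cite{clarke,hz}, see also \cite{ak}. That principle expresses $\cehz(K)$ as the infimum of the same quotient over closed curves. Thus
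\begin{equation}\label{eq:clarke}
|\area(\gamma)|\le\frac{\ell(\gamma)^2}{4\cehz(K)}\qquad\text{for closed }\gamma,
\end{equation}
and $\cehz(K)$ is the largest constant with this property. A dual principle for characteristic chords was developed by Jin and Lu \cite{jl}, but we will not need it.

The first proposition below puts a large lagrangian graph inside $K$, and the second one bounds $K$ from the outside.

\begin{prop}\label{prop:graph}
Let $K$ be a convex body with $0\in\interior(K)$ and let $F=\{p\mid(0,p)\in K\}$. For every $0<r<\A(K,L_0)/5$ there is a smooth function $f$ on $\interior(rF^\sharp)$ such that $(q,\nabla f(q))\in\frac12K$ for all $q$.
\end{prop}

\begin{prop}\label{prop:cyl}
If $a>2\A(K,L)$, then $(K,L)\hookrightarrow(Z_+(a),L_0)$.
\end{prop}

\subsection{Proofs of Theorems \ref{thm:rel} and \ref{thm:abs}}\label{sub:proofs}

We now derive the main results from Theorem \ref{thm:prod} and Propositions \ref{prop:graph} and \ref{prop:cyl}.

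\begin{proof}[Proof of Theorem \ref{thm:rel}]
After an affine symplectic map we may assume that $L=L_0$ and $0\in\interior(K)$. Let $F$, $r$ and $f$ be as in Proposition \ref{prop:graph}. The shear
\[(q,p)\mapsto(q,\nabla f(q))+(0,p)\]
is an injective symplectic map which preserves $q$. It sends the interior of $rF^\sharp\times\frac12F$ onto an open subset of $\frac12K+\frac12K=K$. A map $(q,p)\mapsto(\lambda q,p/\lambda)$ identifies this product with $\sqrt{r/2}\,(F^\sharp\times F)$. So Theorem \ref{thm:prod} gives $(B(a),L_0)\hookrightarrow(K,L_0)$ for every $a<r$. Together with Proposition \ref{prop:cyl}, this yields
\begin{equation}\label{eq:main}
c_Z(K,L)\le\A(K,L)\le10\,c_G(K,L)\le5\,c_G(K).\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abs}]
(a) The fixed set $L$ of the involution $R$ is a lagrangian plane which meets $\interior(K)$. Place the origin in $L\cap\interior(K)$. Then $R$ is linear and $h(-Ru)=h(u)$. If $\gamma=(u_1,\dots,u_m)$ is a polygonal chord, then
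\[(u_1,\dots,u_m,-Ru_m,\dots,-Ru_1)\]
is closed, has length $2\ell(\gamma)$ and has area $2\area(\gamma)$. So \eqref{eq:clarke} gives $\A(K,L)\ge\cehz(K)/2$, and we apply \eqref{eq:main}.

(b) The hypothesis implies that $0\in\interior(Q)$. So we may translate $K$ along $L_0$ to obtain $0\in\interior(K)$. For $v=(0,p)\in L_0$ we have $h(v)=\max_{q\in Q}q\cdot p$, and hence $h(-v)\le\alpha h(v)$. Let $\gamma$ be a polygonal chord whose edges add up to $v$, so that $h(v)\le\ell(\gamma)$. The additional edge $-v$ closes $\gamma$ without changing its area, and the new length is at most $(1+\alpha)\ell(\gamma)$. Therefore $\A(K,L_0)\ge\cehz(K)/(1+\alpha)^2$, and we apply \eqref{eq:main} again.
\end{proof}

\subsection{A volume inequality}

Artstein-Avidan, Milman and Ostrover \cite{amo} used the $M$-ellipsoid to prove Viterbo's inequality up to an implicit universal constant. Since every convex body has a reversible double, we obtain a different proof, in which the constant is explicit and the volume is accounted for by an embedded ball.

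\begin{cor}\label{cor:vol}
Every convex body $K\subset\R^{2n}$ satisfies $\cehz(K)\le10\,(n!\vol(K))^{1/n}$.
\end{cor}

\begin{proof}
Assume that $0\in\interior(K)$, let $\|\cdot\|$ be the gauge function of $K$, and let
\[X=\{(x,x')\mid\|x\|^2+\|x'\|^2\le1\}\subset(\R^{2n}\times\R^{2n},\omega\oplus-\omega).\]
This convex body is reversible, since we can exchange $x$ and $x'$. The length of an edge $(u,u')$ is $(h(u)^2+h(-u')^2)^{1/2}$. By Minkowski's inequality and by \eqref{eq:clarke} applied to each factor, $\cehz(X)\ge\cehz(K)$. Integrating $e^{-\|x\|^2-\|x'\|^2}$ shows that $(2n)!\vol(X)=(n!\vol(K))^2$. Finally $c_G(X)^{2n}\le(2n)!\vol(X)$, so the claim follows from Theorem \ref{thm:abs}(a).
\end{proof}

\begin{rmk}
Applied to the counterexample of \cite{hko}, this proof shows that the constant $10$ in Theorem \ref{thm:abs}(a) cannot be replaced by $1$. We do not expect $10$ to be optimal.
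\end{rmk}

\subsection{Outline of the paper}

In \S\ref{sec:prod} we prove Theorem \ref{thm:prod} with holomorphic functions. In \S\ref{sec:graph} we prove Proposition \ref{prop:graph} by solving a Hamilton--Jacobi inequality. In \S\ref{sec:cyl} we prove Proposition \ref{prop:cyl} by sweeping out $K$ with a family of hypersurfaces. These three sections are independent of each other.

\section{Balls in lagrangian products}\label{sec:prod}

\subsection{Outline}

The general scheme is taken from \cite{oai}. One composes a conformal map onto the disk with finitely many real linear forms and raises the results to a high power. This produces a K\"ahler domain that contains a large ball, and integration along the imaginary directions embeds this domain into a lagrangian product.

In the symmetric case the conformal map is defined on a bounded domain. Its upper and lower boundary arcs produce momenta of opposite signs, which forces $F=-F$. We use instead an unbounded domain that has no lower arc, so that all the momenta have the same sign.

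In this section we identify $\R^{2n}$ with $\C^n$ and write $z=x+iy$ in place of $q+ip$. We let $\iota(z)=-\bar z$, whose fixed set is $L_0$. We normalize $dd^c=\frac i2\partial\bar\partial$, so that $dd^c|z|^2=\omega$.

\subsection{Balls from zeros of high order}

The next lemma is an equivariant form of a known principle, which goes back to McDuff and Polterovich \cite{mp} and is also used in \cite{oai}.

\begin{lemma}\label{lem:ball}
Let $U\subset\C^n$ be an $\iota$-invariant open neighborhood of $0$. Let $G:U\to\C^N$ be a holomorphic map which vanishes only at $0$, and to order at least $k$ there. Suppose that $\tau=|G|^2$ is $\iota$-invariant and that $\{\tau\le t\}$ is compact for every $t<1$. Then for all $\epsilon>0$ and $a<\pi k$ there is a symplectic embedding
\[B(a)\to\big(U,dd^c(\tau+\epsilon|z|^2)\big)\]
which commutes with $\iota$.
\end{lemma}

\begin{proof}
Choose $c$ and $t_0<t_1<1$ such that $a/\pi<c<kt_0$.

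Step 1: We give the potential a logarithmic pole.

Choose a smooth nondecreasing function on $\R$ which equals $t_0$ for $s\ll0$ and equals $e^s$ for $s\ge\log t_1$. Let $\mu$ be its primitive that equals $e^s$ for $s\ge\log t_1$. The function $\mu$ is convex and increasing, and $\log\tau$ is plurisubharmonic. So
\[u=\mu(\log\tau)+\epsilon|z|^2\]
is smooth and strictly plurisubharmonic on $U\setminus\{0\}$. It equals $\phi_0:=\tau+\epsilon|z|^2$ outside a compact subset of $U$. Near the origin, $u\le kt_0\log|z|^2+C$ for some $C$.

Step 2: We replace the pole by a Fubini--Study potential.

Fix $r_0$ such that $\{|z|\le r_0\}\subset U$. For $0<\delta<1$ let
\[f_\delta=c\log(|z|^2+\delta^2)-M.\]
We choose $M$, independently of $\delta$, so that $f_\delta<u-1$ on $\{|z|=r_0\}$. Since $c<kt_0$, there is $\rho\in(0,r_0)$, also independent of $\delta$, such that $f_\delta>u+1$ for $0<|z|\le\rho$. Let $\nu$ be a smooth convex function with $\nu(s)=|s|$ for $|s|\ge1$. We define
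\[\phi_1=\begin{cases}f_\delta&\text{if }|z|\le\rho,\\ \frac12\big(u+f_\delta+\nu(u-f_\delta)\big)&\text{if }\rho\le|z|\le r_0,\\ u&\text{if }|z|\ge r_0.\end{cases}\]
This function is smooth and $\iota$-invariant. It is strictly plurisubharmonic, because $|\nu'|\le1$ and $\nu''\ge0$. The map $z\mapsto\sqrt{c}\,z/\sqrt{|z|^2+\delta^2}$ commutes with $\iota$ and is a symplectomorphism from $(\{|z|<\rho\},dd^c\phi_1)$ onto $B(\pi c\rho^2/(\rho^2+\delta^2))$. For small $\delta$ this ball contains $B(a)$.

Step 3: We return to the original form.

The forms $dd^c((1-s)\phi_0+s\phi_1)$ are K\"ahler for $s\in[0,1]$. Their derivative in $s$ has the compactly supported primitive $d^c(\phi_1-\phi_0)$. Moser's argument therefore gives a symplectomorphism from $(U,dd^c\phi_1)$ to $(U,dd^c\phi_0)$. Both the forms and the primitive change sign under $\iota$. So Moser's vector field is $\iota$-invariant, and its flow commutes with $\iota$.
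\end{proof}

\subsection{A conformal map with one boundary arc}

For $\zeta=s+it$ we let
\[g(\zeta)=1-e^{-i\zeta},\qquad\Omega=\{\zeta\in\C\mid|s|<\pi/2,\ e^t<2\cos s\}.\]
The map $e^{-i\zeta}$ takes $\Omega$ conformally onto the disk of radius $1$ centered at $1$. So $g$ takes $\Omega$ conformally onto the unit disk, and $g(0)=0$. We have
\[|g(\zeta)|^2=D_s(e^t),\qquad\text{where}\quad D_s(r)=1-2r\cos s+r^2.\]
For an integer $k\ge2$ we define
\[J_k(\zeta)=k^2\int_0^{e^t}D_s(r)^{k-1}\,r\,dr.\]
This is a smooth nonnegative function on $\C$ which is nondecreasing in $t$. It satisfies
\begin{equation}\label{eq:J}
ds\wedge dJ_k=k^2|g|^{2k-2}e^{2t}\,ds\wedge dt=dd^c|g^k|^2.
\end{equation}
By the inscribed angle theorem, the argument of $g$ is an affine function of $s$ along $\partial\Omega$. This is the reason behind the following estimate.

\begin{lemma}\label{lem:J}
Let $0<\eta<1$ and $\delta>0$. If $\zeta\in\Omega$ and $\cos s\ge\delta$, then
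\[\frac{J_k(\zeta)}{k}\le\frac{|g(\zeta)|^{2k}}{1-\eta}+\frac{k}{((k-1)\eta\delta)^2}.\]
\end{lemma}

\begin{proof}
We split the integral at $r=(2-\eta)\cos s$. Below this point,
\[0\le D_s(r)=1-r(2\cos s-r)\le1-\eta\delta r\le e^{-\eta\delta r}.\]
So this range contributes at most $k\int_0^\infty re^{-(k-1)\eta\delta r}dr$ to $J_k/k$, which is the second term. Above this point, $D_s'(r)=2(r-\cos s)\ge(1-\eta)r$. So this range, if it is not empty, contributes at most $\frac{1}{1-\eta}\int kD_s^{k-1}D_s'\,dr\le\frac1{1-\eta}D_s(e^t)^k$.
\end{proof}

\subsection{The embedding}

\begin{proof}[Proof of Theorem \ref{thm:prod}]
Fix $0<\eta<1/3$, and choose $b_1,\dots,b_N\in F$ whose convex hull contains $(1-\eta)F$. Let
\begin{gather*}
G(z)=\big(g(b_1\cdot z)^k,\dots,g(b_N\cdot z)^k\big),\qquad\tau=|G|^2,\\
U=\{z\in\C^n\mid b_j\cdot z\in\Omega\text{ for all }j,\ \tau(z)<1\}.
\end{gather*}
The vectors $b_j$ span $\R^n$, the map $g$ is a biholomorphism from $\Omega$ to the unit disk, and $|g|$ is even in $s$. Hence $U$ and $G$ satisfy the hypotheses of Lemma \ref{lem:ball}.

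For $\epsilon>0$ we define $\Psi:U\to\R^{2n}$ by
\[\Psi(x+iy)=\Big(x,\ \epsilon y+\sum_jJ_k(b_j\cdot z)\,b_j\Big).\]
By \eqref{eq:J},
\[\Psi^*\omega=\epsilon\omega+\sum_jd(b_j\cdot x)\wedge d\big(J_k(b_j\cdot z)\big)=dd^c(\tau+\epsilon|z|^2).\]
For fixed $x$, the second component of $\Psi$ is the gradient of a strictly convex function of $y\in\R^n$. So $\Psi$ is injective, and it is a symplectic embedding. Moreover $\Psi^{-1}(L_0)$ is the fixed set of $\iota$ in $U$. From Lemma \ref{lem:ball} we obtain
\begin{equation}\label{eq:ballU}
(B(a),L_0)\hookrightarrow(\Psi(U),L_0)\qquad\text{for all }a<\pi k.
\end{equation}

It remains to locate $\Psi(U)$. On $U$ we have $b_j\cdot y<\log2$ for every $j$. The origin is an interior point of the convex hull of the $b_j$, so $|y|$ is bounded on $U$ by a constant that does not depend on $k$. Hence there is $\delta>0$, independent of $k$, such that
\[\cos(b_j\cdot x)>\tfrac12e^{b_j\cdot y}\ge\delta\qquad\text{on }U.\]
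Since $\tau<1$, Lemma \ref{lem:J} shows that for large $k$,
\[\sum_jJ_k(b_j\cdot z)\le\frac{k}{1-2\eta}\qquad\text{on }U.\]
The numbers $J_k(b_j\cdot z)$ are nonnegative and $0\in F$, so $\sum_jJ_k(b_j\cdot z)b_j\in\frac k{1-2\eta}F$. We also have $|b_j\cdot x|<\pi/2$ for every $j$. If we fix such a $k$ and take $\epsilon$ small, it follows that
\[\Psi(U)\subset\frac{\pi}{2(1-\eta)}F^\sharp\times\frac{k}{1-3\eta}F.\]
After rescaling the two factors, \eqref{eq:ballU} gives $(B(a),L_0)\hookrightarrow(F^\sharp\times F,L_0)$ for every $a<2(1-\eta)(1-3\eta)$. Since $\eta$ can be arbitrarily small, the theorem follows.
\end{proof}

\section{Lagrangian graphs in convex bodies}\label{sec:graph}

We obtain the function $f$ of Proposition \ref{prop:graph} by smoothing an action potential, as in the theory of Ma\~n\'e's critical value \cite{cipp}. The point is to deduce from \eqref{eq:iso} that this potential is finite.

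\begin{proof}[Proof of Proposition \ref{prop:graph}]
Let $\A=\A(K,L_0)$, $\rho=\A/5$ and $E=\rho F^\sharp$. We write vectors as $u=(u^q,u^p)$. For a polygonal path $\gamma$ in $\R^{2n}$, we let $\ell(\gamma)$ be the sum of $h$ over its edges and $I(\gamma)=\int_\gamma q\cdot dp$. Both quantities are additive under subdivision and invariant under translations along $L_0$. If both ends of $\gamma$ lie in $L_0$, then its edges form a polygonal chord whose area is $I(\gamma)$. For $q\in E$ we define
\[S(q)=\inf_\gamma\Big(\tfrac12\ell(\gamma)-I(\gamma)\Big),\]
where $\gamma$ runs over the polygonal paths in $E\times\R^n$ from $L_0$ to $\{q\}\times\R^n$.

Step 1: For every $q\in E$ there is a vector $e(q)$ with $e(q)^q=q$ and $h(e(q))\le\rho$.

The linear function $(0,p)\mapsto-p\cdot q$ on $L_0$ is at most $\rho$ on $K\cap L_0$. By the Hahn--Banach theorem, applied to the gauge function of $K$, it extends to a linear function which is at most $\rho$ on $K$. This extension is $\omega(\cdot,e(q))$ for a vector $e(q)$ as required. We take $e(0)=0$. Since $E=-E$, the vector $e(-q)$ is defined as well.

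Step 2: The function $S$ is finite.

Let $\gamma$ be a path as in the definition of $S(q)$. We cut it into $N\le1+\ell(\gamma)/(2\rho)$ consecutive arcs $\gamma_1,\dots,\gamma_N$ of length at most $2\rho$. Let $q_0=0,q_1,\dots,q_N=q$ be the $q$-coordinates of their endpoints. We form two kinds of paths that start and end on $L_0$:
\begin{itemize}
\item $\widehat\gamma_i$ has the edge $e(q_{i-1})$, then the edges of $\gamma_i$, and then the edge $e(-q_i)$;
\item $\beta_i$ has the two edges $e(q_i)$ and $e(-q_i)$.
\end{itemize}
Their lengths are at most $4\rho$ and $2\rho$, respectively. By \eqref{eq:iso},
\[|I(\widehat\gamma_i)|\le\frac{4\rho^2}{\A},\qquad|I(\beta_i)|\le\frac{\rho^2}{\A}.\]
Up to translations along $L_0$, the edges that we added to the arcs $\gamma_i$ make up $\beta_1,\dots,\beta_{N-1}$ and the last edge of $\widehat\gamma_N$. The integral $C(q)$ of $q\cdot dp$ over this last edge depends only on $q$. So
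\[I(\gamma)+C(q)=\sum_{i=1}^NI(\widehat\gamma_i)-\sum_{i=1}^{N-1}I(\beta_i)\le\frac{5\rho^2N}{\A}=\rho N\le\tfrac12\ell(\gamma)+\rho.\]
Therefore $S(q)\ge C(q)-\rho$.

Step 3: For almost every $q\in\interior(E)$, the point $(q,-\nabla S(q))$ lies in $\frac12K$.

Suppose that $q$ and $q+u^q$ lie in $E$. By adding the edge $u$ at the end of a path, we see that
\begin{equation}\label{eq:sub}
S(q+u^q)-S(q)\le\tfrac12h(u)-\big(q+\tfrac12u^q\big)\cdot u^p.
\end{equation}
The case $u^p=0$ shows that $S$ is Lipschitz, and hence differentiable almost everywhere. At an interior point of differentiability we replace $u$ by $tu$ in \eqref{eq:sub} and let $t\to0^+$. This gives
\[\omega\big((q,-\nabla S(q)),u\big)=q\cdot u^p+\nabla S(q)\cdot u^q\le\tfrac12h(u)\qquad\text{for all }u\in\R^{2n}.\]
These inequalities define $\frac12K$.

Step 4: We smooth $S$.

Let $r<\rho$, and let $f$ be the convolution of $-S$ with an even nonnegative mollifier of small support. Then $f$ is defined and smooth on $\interior(rF^\sharp)$. The point $(q,\nabla f(q))$ is an average of points $(q',-\nabla S(q'))$, so it lies in the convex set $\frac12K$.
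\end{proof}

\section{Embedding a convex body into $Z_+(a)$}\label{sec:cyl}

In this section we prove Proposition \ref{prop:cyl}. Its analogue for closed characteristics in $\R^4$ is a theorem of Abbondandolo, Edtmair and Kang \cite{aek}, whose proof relies on holomorphic curves. Our argument is elementary. It starts from a shortest polygonal chord. The idea of reordering the edges of a minimizer appears in \cite{hk}.

\begin{lemma}\label{lem:polygon}
Let $K$ be strictly convex, let $0\in L\cap\interior(K)$ and let $a>2\A(K,L)$. There are vectors $v_1,\dots,v_m$, with $m\ge2$ and $v_m\in L$, and a point $o\in L$ with the following properties, where $\psi_j(x)=\omega(x,v_j)$ and $k_j=\omega(v_j,v_{j+1})$.
\begin{enumerate}[(a)]
\item $k_1+\dots+k_{m-1}<a$.
\item On $K-o$ we have $\psi_1\le0$, and $\psi_{j+1}-\psi_j\le k_j$ for $1\le j<m$.
\item $\omega(v_i,v_j)>0$ whenever $i<j$.
\end{enumerate}
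\end{lemma}

\begin{proof}
Fix a bound on the number of edges. Among the polygonal chords of positive area that obey it, the quotient $\ell^2/(4\area)$ attains a minimum $\A'$, by compactness. If the bound is large, then $\A'<a/2$. Let $\gamma=(u_1,\dots,u_m)$ be a minimizer with no zero edges, scaled so that $\ell(\gamma)=2\area(\gamma)$. Then $\area(\gamma)=\A'$. Let $v_0=0$ and $v_j=u_1+\dots+u_j$. Since $2\area(\gamma)=\sum_jk_j$, we obtain (a).

As $K$ is strictly convex, $h$ is differentiable at every $u\ne0$. Its derivative is $\omega(x(u),\cdot)$, where $x(u)\in K$ is the point at which $\omega(\cdot,u)$ is maximal. By our scaling, the first variations of $\ell$ and $\area$ agree at $\gamma$. This means that
\[\sum_j\omega\Big(x(u_j)-\frac{v_{j-1}+v_j}2,\ \xi_j\Big)=0\qquad\text{whenever }\sum_j\xi_j\in L.\]
Since $L$ is lagrangian, there is $o\in L$ such that
\begin{equation}\label{eq:el}
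x(u_j)=o+\frac{v_{j-1}+v_j}2\qquad\text{for all }j.
\end{equation}
So the maximum of $\omega(\cdot,u_j)$ on $K-o$ is $\omega(v_{j-1},v_j)$, which is (b).

Let $1\le i<j\le m$. Exchanging the blocks $(u_1,\dots,u_i)$ and $(u_{i+1},\dots,u_j)$ preserves the length and subtracts $\omega(v_i,v_j)$ from the area. Hence $\omega(v_i,v_j)\ge0$. Suppose that equality holds. Then the new chord is also a minimizer, and it satisfies \eqref{eq:el} with some $o'\in L$. The midpoint of the edge $u_j$ has moved by $-v_i$, so $v_i=o'-o\in L$. Thus $(u_1,\dots,u_i)$ and $(u_{i+1},\dots,u_m)$ are polygonal chords whose areas add up to $\area(\gamma)$. If $\ell_1,\ell_2>0$ are their lengths, then
\[4\A'\area(\gamma)\le\ell_1^2+\ell_2^2<\ell(\gamma)^2,\]
a contradiction. This proves (c).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cyl}]
Place the origin in $L\cap\interior(K)$. If $K\subset K'\subset\lambda K$, then $\A(K',L)\le\lambda^2\A(K,L)$. So we may enlarge $K$ slightly and assume that it is strictly convex. We apply Lemma \ref{lem:polygon} and replace $K$ by $K-o$, which does not change $L$. Let $e=v_1-v_m$. By Lemma \ref{lem:polygon}(c), we have $\omega(e,v_j)>0$ for every $j$. We fix a hyperplane $\Pi=\{\omega(e,\cdot)=c_0\}$ with $c_0<\min_K\omega(e,\cdot)$. The construction depends on two small numbers $\delta,\eta\in(0,1)$, and the letter $C$ denotes constants that do not depend on them.

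Step 1: We define the first coordinate $H$.

Let $M=m+1+\max_j\max_K|\psi_j|$. For $1\le j<m$ choose a smooth nonincreasing function $b_j(t)$ which equals $M$ for $t\le m-1-j$ and vanishes for $t\ge m-j$. Let $b_m=0$, and let $a_j(t)=b_j(t)-\eta t$. Choose a smooth function $\chi$ such that $\chi(0)=1$, $\chi'<0$ on $(-\infty,\delta)$ and $\chi=0$ on $[\delta,\infty)$. For $x\in\R^{2n}$ consider the equation
\begin{equation}\label{eq:H}
\sum_{j=1}^m\chi\big(\psi_j(x)+a_j(t)\big)=1.
\end{equation}
The left side vanishes for $t\ll0$, exceeds $1$ for $t\gg0$, and has positive derivative in $t$ wherever it is positive. So \eqref{eq:H} has a unique solution $t=H(x)$, and $H$ is smooth. Each term of \eqref{eq:H} is at most $1$, so
\begin{equation}\label{eq:pos}
\psi_j+a_j(H)\ge0\qquad\text{for all }j.
\end{equation}
Since $\psi_1\le0$ on $K$, it follows that $H<m-1$ on $K$.

Differentiating \eqref{eq:H}, we find that $dH=\omega(\cdot,Y)$ for a vector field
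\begin{equation}\label{eq:Y}
Y=\sum_j\lambda_jv_j,\qquad\lambda_j\ge0,\qquad\sum_j\lambda_j\,|a_j'(H)|=1.
\end{equation}
Here $\lambda_j$ is a positive multiple of $-\chi'(\psi_j+a_j(H))$. In particular $\lambda_j=0$ wherever $\psi_j+a_j(H)\ge\delta$.

Step 2: We complete $H$ to global symplectic coordinates.

By \eqref{eq:Y}, the sum $\sum_j\lambda_j$ lies between two positive constants. So $Y$ is complete, and $\omega(e,Y)=dH(e)$ is bounded below by a positive constant. Hence the orbit of each point $x$ meets $\Pi$ exactly once, and transversally. Let $y(x)\in\Pi$ be the intersection point and let $\Theta(x)$ be the time that the flow takes from $y(x)$ to $x$. Then $\Theta>0$ on $K$.

The quotient $\Pi/\R e$ is a symplectic affine space of dimension $2n-2$, with a form $\omega'$. The function $H$ is constant along the orbits of $Y$, and it restricts to a diffeomorphism onto $\R$ on each line parallel to $e$. Therefore
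\[\Phi=(H,\Theta,[y]):\R^{2n}\to\R^2\times\Pi/\R e\]
is a diffeomorphism. The closed form $\omega-dH\wedge d\Theta$ has $Y$ in its kernel, and it restricts to $\omega$ on $\Pi$. So it equals $[y]^*\omega'$, which shows that $\Phi$ is symplectic.

Step 3: We estimate $\Theta$ on $K\cap\{H\ge0\}$.

Let $x\in K$ with $t=H(x)\in[m-1-i,m-i]$, where $1\le i<m$. Then $b_j(t)=M$ for $j<i$, $b_j(t)=0$ for $j>i$, and $b_j'(t)=0$ for $j\ne i$. Let $x(s)$, for $0\le s\le\Theta(x)$, be the orbit from $y(x)$ to $x$. Along it,
\begin{equation}\label{eq:dpsi}
\frac{d}{ds}\psi_l=\sum_{j<l}\lambda_j\,\omega(v_j,v_l)-\sum_{j>l}\lambda_j\,\omega(v_l,v_j).
\end{equation}
Suppose that $\lambda_1,\dots,\lambda_{l-1}$ vanish along this orbit. Then $\psi_l$ is nonincreasing, by Lemma \ref{lem:polygon}(c). If moreover $b_l(t)=M$, then $\psi_l+a_l(t)>\delta$ at the endpoint $x$, and hence along the whole orbit. So $\lambda_l$ vanishes too. By induction, $\lambda_1,\dots,\lambda_{i-1}$ vanish and $\psi_i$ is nonincreasing.

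We claim that
\begin{equation}\label{eq:claim}
\int_0^{\Theta(x)}\lambda_i\,ds\le\Big(1-\frac{b_i(t)}{k_i}+C(\delta+\eta)\Big)_+.
\end{equation}
If $\psi_i+a_i(t)>\delta$ along the orbit, then the integral is zero. Otherwise let $s_0$ be the first time at which $\psi_i+a_i(t)\le\delta$, and let $\Lambda_j=\int_{s_0}^{\Theta(x)}\lambda_j\,ds$. The left side of \eqref{eq:claim} is $\Lambda_i$. By \eqref{eq:pos}, the function $\psi_i$ decreases by at most $\delta$ after $s_0$. So \eqref{eq:dpsi} for $l=i$ and Lemma \ref{lem:polygon}(c) give $\Lambda_j\le C\delta$ for all $j>i$. Now \eqref{eq:dpsi} for $l=i+1$ gives
\[k_i\Lambda_i\le\psi_{i+1}(x)-\psi_{i+1}(x(s_0))+C\delta.\]
By \eqref{eq:pos} we have $\psi_{i+1}(x(s_0))\ge\eta t\ge0$, and by Lemma \ref{lem:polygon}(b),
\[\psi_{i+1}(x)\le k_i+\psi_i(x)\le k_i+\delta-b_i(t)+\eta t.\]
This proves \eqref{eq:claim}.

The function $\omega(e,\cdot)$ increases by at most $C$ along the orbit, so $\int\sum_j\lambda_j\,ds\le C$. Integrating the last identity of \eqref{eq:Y}, we obtain
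\[\Theta(x)\le\theta(t):=|b_i'(t)|\Big(1-\frac{b_i(t)}{k_i}+C(\delta+\eta)\Big)_++C\eta.\]
The function $\theta$ is continuous on $[0,m-1]$. Changing variables on each unit interval, we get
\[\int_0^{m-1}\theta\,dt\le\big(1+C(\delta+\eta)\big)^2\sum_{i=1}^{m-1}\frac{k_i}2+Cm\eta.\]
By Lemma \ref{lem:polygon}(a), we can fix $\delta$ and $\eta$ so that this is less than $a/2$.

Step 4: We find the image of $L$.

We have $b_j(0)=M$ for all $j<m$. So a point $x\in K$ satisfies $H(x)=0$ if and only if it lies in the hyperplane $\Sigma=\{\psi_m=0\}$. In this case the induction of Step 3 shows that $\lambda_1,\dots,\lambda_{m-1}$ vanish along the orbit from $y(x)$ to $x$. This orbit is therefore a segment parallel to $v_m$. Hence on $K\cap\Sigma$ the map $[y]$ agrees with the affine map $\Sigma\to\Pi/\R e$ given by projecting to $\Pi$ along $v_m$. This affine map induces a symplectic isomorphism $\Sigma/\R v_m\to\Pi/\R e$. Since $v_m\in L\subset\Sigma$, the plane $L$ is the preimage of a lagrangian plane $L'\subset\Pi/\R e$. We identify $\Pi/\R e$ with $\R^{2n-2}$ by an affine symplectic map so that $L'=\{q_2=\dots=q_n=0\}$. Then, with $(q_1,p_1)=(H,\Theta)$, we have $K\cap\Phi^{-1}(L_0)=K\cap L$.

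Step 5: We adjust the first two coordinates.

Let $W\subset\R^2$ be the region such that $Z_+(a)=W\times\R^{2n-2}$. By Step 3 and the compactness of $K$, there is a smooth positive function $\tilde\theta$ on $\R$ such that $0<\Theta<\tilde\theta(H)$ on $K$ and $\int_0^{m-1}\tilde\theta<a/2$. The part of $W$ in $\{q_1>0\}$ has area $a/2$, and its part in $\{q_1<0\}$ has infinite area. So there is a smooth positive function $w$ on $(-\infty,\sqrt{a/\pi})$ such that
\[\{|p_1|<w(q_1)\}\subset W,\qquad\int_{-\infty}^0w=\infty,\qquad\int_0^{\sqrt{a/\pi}}2w>\int_0^{m-1}\tilde\theta.\]
For $t<m-1$ we define $\beta(t)$ by $\int_0^{\beta(t)}2w=\int_0^t\tilde\theta$. The map
\[(t,s)\mapsto\Big(\beta(t),\ \frac{s-\tilde\theta(t)/2}{\beta'(t)}\Big)\]
is an area-preserving embedding of $\{t<m-1,\ 0<s<\tilde\theta(t)\}$ into $W$, and $\beta(t)=0$ only for $t=0$. Composing $\Phi$ with the product of this map and the identity of $\R^{2n-2}$, we conclude that $(K,L)\hookrightarrow(Z_+(a),L_0)$.
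\end{proof}

\begin{thebibliography}{99}

\bibitem{abe} A.~Abbondandolo, G.~Benedetti and O.~Edtmair, \emph{Symplectic capacities of domains close to the ball and Banach--Mazur geodesics in the space of contact forms}, Duke Math. J. 174 (2025).

\bibitem{aek} A.~Abbondandolo, O.~Edtmair and J.~Kang, \emph{On closed characteristics of minimal action on a convex three-sphere}, arXiv:2412.01777.

\bibitem{abks} A.~Akopyan, A.~Balitskiy, R.~Karasev and A.~Petrova, \emph{Elementary approach to closed billiard trajectories in asymmetric normed spaces}, Proc. Amer. Math. Soc. 144 (2016).

\bibitem{ak} A.~Akopyan and R.~Karasev, \emph{Estimating symplectic capacities from lengths of closed curves on the unit spheres}, arXiv:1801.00242.

\bibitem{amo} S.~Artstein-Avidan, V.~Milman and Y.~Ostrover, \emph{The $M$-ellipsoid, symplectic capacities and volume}, Comment. Math. Helv. 83 (2008).

\bibitem{bc} J.-F.~Barraud and O.~Cornea, \emph{Lagrangian intersections and the Serre spectral sequence}, Ann. of Math. 166 (2007).

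\bibitem{clarke} F.~Clarke, \emph{A classical variational principle for periodic Hamiltonian trajectories}, Proc. Amer. Math. Soc. 76 (1979).

\bibitem{cipp} G.~Contreras, R.~Iturriaga, G.~P.~Paternain and M.~Paternain, \emph{Lagrangian graphs, minimizing measures and Ma\~n\'e's critical values}, Geom. Funct. Anal. 8 (1998).

\bibitem{cgh} D.~Cristofaro-Gardiner and R.~Hind, \emph{On the agreement of symplectic capacities in high dimension}, arXiv:2307.12125.

\bibitem{go} E.~Gluskin and Y.~Ostrover, \emph{Asymptotic equivalence of symplectic capacities}, Comment. Math. Helv. 91 (2016).

\bibitem{ghr} J.~Gutt, M.~Hutchings and V.~G.~B.~Ramos, \emph{Examples around the strong Viterbo conjecture}, J. Fixed Point Theory Appl. 24 (2022).

\bibitem{hk} P.~Haim-Kislev, \emph{On the symplectic size of convex polytopes}, Geom. Funct. Anal. 29 (2019).

\bibitem{hko} P.~Haim-Kislev and Y.~Ostrover, \emph{A counterexample to Viterbo's conjecture}, arXiv:2405.16513.

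\bibitem{hz} H.~Hofer and E.~Zehnder, \emph{Symplectic invariants and Hamiltonian dynamics}, Birkh\"auser, 1994.

\bibitem{jl} R.~Jin and G.~Lu, \emph{Representation formula for coisotropic Hofer--Zehnder capacity of convex bodies and related results}, preprint, 2019.

\bibitem{lr} S.~Lisi and A.~Rieser, \emph{Coisotropic Hofer--Zehnder capacities and non-squeezing for relative embeddings}, J. Symplectic Geom. 18 (2020).

\bibitem{mp} D.~McDuff and L.~Polterovich, \emph{Symplectic packings and algebraic geometry}, Invent. Math. 115 (1994).

\bibitem{oai} OpenAI, \emph{Symplectic balls in symmetric polar products}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{osticm} Y.~Ostrover, \emph{When symplectic topology meets Banach space geometry}, Proceedings of the ICM, Seoul, 2014.

\bibitem{ramos} V.~G.~B.~Ramos, \emph{Symplectic embeddings and the lagrangian bidisk}, Duke Math. J. 166 (2017).

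\bibitem{vit} C.~Viterbo, \emph{Metric and isoperimetric problems in symplectic geometry}, J. Amer. Math. Soc. 13 (2000).

\end{thebibliography}

\end{document}
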